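\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{eucal}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\cO}{\mathscr{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\js}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title[A short proof of bounded generation of $\SL_2$]{A short proof of bounded generation of $\SL_2$ over rings of $S$-integers with infinitely many units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Morgan, Rapinchuk and Sury showed that nine elementary factors suffice for any matrix in $\SL_2(\cO)$ when $\cO$ is a ring of $S$-integers with infinitely many units in a number field. We give a short proof of their theorem, based on Eisenstein's criterion, Artin reciprocity and the abelian case of Chebotarev's Density Theorem. It lowers the bound to six, which is best possible.
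\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k$ and a finite set $S$ of places of $k$ that includes the archimedean ones, and let
$$
\cO=\cO_{k,S}=\{x\in k \mid v(x)\geq 0 \ \text{for all}\ v\notin S\}
$$
be the ring of $S$-integers. The \emph{elementary} matrices over $\cO$ are
$$
E_{12}(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}
\quad\text{and}\quad
E_{21}(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}
\qquad (x\in\cO).
$$
When $\cO^\times$ is infinite they generate $\SL_2(\cO)$ \cite{Vas}, and A.~V.~Morgan, A.~S.~Rapinchuk and B.~Sury \cite[Theorem 1.1]{MRS} proved that no matrix needs more than 9 of them. Our purpose is to give a simple proof of this result, in the following sharper form.

\begin{thm}\label{T:Main}
If $\cO=\cO_{k,S}$ has infinitely many units, then each matrix in $\SL_2(\cO)$ can be written as a product of at most $6$ elementary matrices.
\end{thm}

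The problem goes back to G.~Cooke and P.~J.~Weinberger \cite{CW}, who obtained the bound 9 under a Generalized Riemann Hypothesis. D.~Carter, G.~Keller and E.~Paige proved unconditionally that some bound exists, by a model-theoretic argument presented in \cite{Mo}. M.~Vsemirnov \cite{Vs} obtained the bound 5 for $\Z[1/p]$, and his work was the starting point of \cite{MRS}. Later, B.~W.~Jordan and Y.~Zaytman \cite{JZ} modified one step of \cite{MRS} to get 8 when $S$ contains a real or a finite place. They also showed that the conditional method of \cite{CW} gives 7 in general. An unconditional bound of 7, due to B.~Kunyavski\u{\i}, D.~W.~Morris and A.~S.~Rapinchuk, is announced in \cite{KPV2}; we have not seen its proof. In the other direction, Cooke and Weinberger found a totally imaginary quartic field for which 5 factors do not suffice (see the account in \cite{KPV1}).

The arguments of \cite{MRS} and \cite{JZ} first use the power reciprocity law to turn an entry of the matrix into a $\mu$-th power, where $\mu$ is the number of roots of unity in $k$. They then make an entry a unit. This requires a description of the abelian subextensions of radical extensions and the construction of a suitable automorphism of a nonabelian extension. None of this is needed here. Our proof is the chain
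\begin{equation}\label{E:Chain}
(a,b)\Rightarrow(a,\beta)\Rightarrow(\pi^t,\beta)\Rightarrow(\pi^t,ru^j)\Rightarrow(1,ru^j)\Rightarrow(1,0)
\end{equation}
of elementary transformations of the first row, where $\beta$, $\pi$, $r$ are prime elements and $u$ is any unit of infinite order.

We take from \cite{MRS} the idea of passing to a high power $\pi^t$ of a prime of degree one, at which $u$ generates a dense subgroup of an open group of local units. We also take from there the device of choosing an exponent by two independent congruences. Two things are done differently. First, we do not try to make the second entry a unit, but only a divisor of $\pi^t-1$. The prime $r$ can then be chosen \emph{after} $\pi$, and $u$ has to satisfy no condition. Second, we require $\pi-1$ to be a uniformizer at certain primes. This takes over the role of the conditions on residue symbols in \cite[Lemma 4.4]{MRS}, and it reduces all the field theory to Eisenstein's criterion. The use of radical extensions to control the order of an element modulo a prime is classical; see \cite{Ha}, \cite{Pe}.

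As in \cite{MRS}, the theorem has the following consequence.

\begin{cor}\label{C:BG}
If $\cO^\times$ is infinite, then $\SL_2(\cO)$ is boundedly generated, i.e.\ it is a product of finitely many cyclic subgroups.
\end{cor}

The hypothesis excludes only $\Z$ and the rings of integers of imaginary quadratic fields, for which both statements fail \cite[\S1]{MRS}.

The paper is organized as follows. In \S2 we prove a lemma on radical extensions. In \S3 we collect the number theory we need and prove the key statement, Theorem \ref{T:Key}. Theorem \ref{T:Main} and Corollary \ref{C:BG} are deduced in \S4. In \S5, on which nothing else depends, we show that 6 is the exact bound for the ring of integers of every totally imaginary field of degree at least 4.

\medskip

\noindent{\bf Notations and conventions.} The ring of integers of a number field $F$ is denoted $\cO_F$. A \emph{prime} of $F$ is a nonzero prime ideal $\mathfrak p_v$ of $\cO_F$, which we identify with its valuation $v\colon F^\times\to\Z$, normalized to be surjective. A \emph{prime element} is a generator of such an ideal. For an integer $N\geq1$, the set of primes of $k$ dividing $N$ is denoted $V(N)$, and $\zeta_N$ is a primitive $N$-th root of unity. The letter $\ell$ always stands for a rational prime, and density means Dirichlet density. For nonzero $a\in\cO$, the Chinese Remainder Theorem gives $\cO/a\cO=\cO_k/(a\cO\cap\cO_k)$, so every class modulo $a\cO$ has a representative in $\cO_k$.

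\section{Radical extensions}

\begin{lem}\label{L:Rad}
Let $E/k$ be a finite Galois extension, let $\pi\in\cO_k$ and $M\geq1$, and set $K=k(\theta)$ where $\theta^M=\pi$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $v(\pi)=1$ for some prime $v$ of $k$ unramified in $E$;
\item[(b)] for each $\ell\mid M$, we have $v(\pi-1)=1$ for some $v\in V(\ell)$ unramified in $E$.
\end{enumerate}
Then the restriction map $\Gal(KE/K)\to\Gal(E/k)$ is an isomorphism.
\end{lem}

\begin{proof}
The map is injective, so we need $[KE:K]=[E:k]$. Since $[KE:E]\leq[K:k]\leq M$, it suffices to show that $M$ divides $[KE:E]$.

In case (a), the polynomial $X^M-\pi$ is Eisenstein at any prime of $E$ above $v$. In case (b), let $\ell^e>1$ be the exact power of $\ell$ dividing $M$. The polynomial $(X+1)^{\ell^e}-\pi$ has constant term $1-\pi$, and its intermediate coefficients are divisible by $\ell$. So it is Eisenstein at any prime of $E$ above $v$. It has the root $\theta^{M/\ell^e}-1\in KE$, hence $\ell^e$ divides $[KE:E]$. This holds for every $\ell\mid M$.
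\end{proof}

\section{Results from Algebraic Number Theory}

\noindent{\bf 1. $\Q$-split primes.} Following \cite{MRS}, we call a prime $v$ of a number field $F$ \emph{$\Q$-split} if $F_v=\Q_p$ with $p>2$. The $\Q$-split primes have density 1, because all but finitely many of the others have residue degree at least 2 over $\Q$. We will use their completions through the following standard fact (cf.\ \cite[Lemma 3.2]{MRS}).

\begin{lem}\label{L:Open}
Let $p>2$ be a prime and let $u\in\Z_p^\times$ have infinite order. Then the closure of $\langle u\rangle$ contains $1+p^s\Z_p$ for some $s\geq1$.
\end{lem}

\begin{proof}
Let $s$ be the valuation of $u^{p-1}-1$; then $1\leq s<\infty$. The logarithm is an isomorphism of topological groups $1+p^s\Z_p\to p^s\Z_p$. It takes $u^{p-1}$ to an element of valuation $s$, whose integer multiples are dense in $p^s\Z_p$.
\end{proof}

\noindent{\bf 2. Dirichlet's Theorem for $\Q$-split primes.} We rely on two classical theorems (see \cite[Ch.~VI, \S\S6--7 and Ch.~VII, \S13]{Ne}).

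\smallskip

\noindent\emph{Artin reciprocity.} For each nonzero ideal $\mathfrak m$ of $\cO_k$ there is a finite abelian extension $k(\mathfrak m)/k$, unramified at the primes not dividing $\mathfrak m$, such that the Artin map identifies the ray class group modulo $\mathfrak m$ with $\Gal(k(\mathfrak m)/k)$. For a nonzero $c\in\cO_k$ prime to $\mathfrak m$, let $\sigma_c$ be the image of $c\cO_k$ under this map. By the definition of ray classes,
\begin{equation}\label{E:Artin}
\text{any prime $\mathfrak r\nmid\mathfrak m$ with Frobenius $\sigma_c$ has a generator $r\equiv c \pmod{\mathfrak m}$.}
\end{equation}

\noindent\emph{Chebotarev's Density Theorem (abelian case).} If $L/F$ is an abelian extension of number fields and $\sigma\in\Gal(L/F)$, then the primes of $F$ that are unramified in $L$ and have Frobenius $\sigma$ form a set of density $1/[L:F]$.

\smallskip

Taking $L/F=k(\mathfrak m)/k$ and $\sigma=\sigma_c$, and discarding the primes that are not $\Q$-split, we obtain the following well-known form of Dirichlet's Theorem.

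\begin{thm}\label{T:Dir}
Let $\mathfrak m$ be a nonzero ideal of $\cO_k$. Every invertible class modulo $\mathfrak m$ contains generators of infinitely many $\Q$-split primes of $k$.\qed
\end{thm}

\noindent{\bf 3. Key statement.} The next result replaces \cite[Theorem 3.7]{MRS}.

\begin{thm}\label{T:Key}
Let $N\geq1$ be an integer, and let $\pi\in\cO_k$ be a prime element such that $v(\pi-1)=1$ for all $v\in V(N)$. Then for any $s\geq1$ and any $c\in\cO_k$ prime to $\pi$, there exist $r\in\cO_k$ and an integer $t\geq1$ such that
$$
r\equiv c \pmod{\pi^s},\qquad t\equiv1\pmod N,\qquad \pi^t\equiv1\pmod r.
$$
\end{thm}

\begin{proof}
The hypothesis implies that $\pi$ is prime to $N$. Let $R=k(\mathfrak m)$ for $\mathfrak m=\pi^s\cO_k$. Since $[k(\zeta_{\ell^n}):k]\to\infty$ as $n\to\infty$, we can fix $n\geq1$ such that
\begin{equation}\label{E:Dens}
\sum_{\ell\mid N}\frac{1}{[k(\zeta_{\ell^n}):k]}<\frac{1}{[R:k]}.
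\end{equation}
Set $M=N^n$ and $K=k(\theta)$, where $\theta^M=\pi$. The field $R$ is unramified at all $v\in V(N)$, and for $\ell\mid N$ the field $k(\zeta_{\ell^n})$ is unramified at $\pi$. So parts (b) and (a) of Lemma \ref{L:Rad} give, respectively,
$$
\Gal(KR/K)\simeq\Gal(R/k)\qquad\text{and}\qquad [K(\zeta_{\ell^n}):K]=[k(\zeta_{\ell^n}):k].
$$

We now apply Chebotarev's Theorem over $K$. The primes of $K$ whose Frobenius in $KR/K$ restricts to $\sigma_c$ on $R$ have density $1/[R:k]$. The primes of $K$ that split completely in $K(\zeta_{\ell^n})$ have density $1/[k(\zeta_{\ell^n}):k]$. By (\ref{E:Dens}), there is a $\Q$-split prime $\mathfrak Q\nmid N\pi$ of $K$ that is of the first kind, and is not of the second kind for any $\ell\mid N$. Its residue field is $\mathbb F_q$ for a rational prime $q$, and the latter condition says that
\begin{equation}\label{E:q}
\ell^n\nmid q-1\quad\text{for all}\ \ \ell\mid N.
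\end{equation}

The prime $\mathfrak r=\mathfrak Q\cap\cO_k$ has the same residue field as $\mathfrak Q$, so its Frobenius in $R/k$ is $\sigma_c$. By (\ref{E:Artin}), it has a generator $r\equiv c\pmod{\pi^s}$. The image of $\pi=\theta^M$ in $\cO_k/r\cO_k=\cO_K/\mathfrak Q=\mathbb F_q$ is a nonzero $M$-th power, so its order $e$ divides $(q-1)/\gcd(M,q-1)$. This number is prime to $N$ by (\ref{E:q}). It remains to take for $t$ a positive multiple of $e$ that is congruent to $1$ modulo $N$.
\end{proof}

\section{Proof of Theorem \ref{T:Main}}

Multiplying a matrix on the right by $E_{12}(x)$ or $E_{21}(x)$ replaces its first row $(a,b)$ by $(a,b+xa)$ or $(a+xb,b)$, respectively. We denote one such step by $\Rightarrow$. Thus, a step replaces one entry by any element of $\cO$ congruent to it modulo the other entry. A matrix in $\SL_2(\cO)$ with first row $(1,0)$ is elementary. So it is enough to bring the first row $(a,b)$ of an arbitrary matrix in $\SL_2(\cO)$ to $(1,0)$ in at most five steps.

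\begin{proof}[Proof of Theorem \ref{T:Main}]
If $a=0$, then $b$ is a unit and $(0,b)\Rightarrow(1,b)\Rightarrow(1,0)$. Assume that $a\neq0$. Since $\cO^\times$ is infinite and $k$ has finitely many roots of unity, we can fix $u\in\cO^\times$ of infinite order.

\smallskip

\emph{Choice of $\beta$.} Theorem \ref{T:Dir} with $\mathfrak m=a\cO\cap\cO_k$ gives a prime element $\beta\in\cO_k$, generating a prime outside $S$, such that
\begin{equation}\label{E:1}
\beta\equiv b\pmod{a\cO}.
\end{equation}
Set $N=|\cO_k/\beta\cO_k|-1$. Both $a$ and $N$ are prime to $\beta$.

\smallskip

\emph{Choice of $\pi$.} For $v\in V(N)$, pick $\varpi_v\in\cO_k$ with $v(\varpi_v)=1$. The conditions
$$
\pi\equiv a\pmod{\beta\cO}\qquad\text{and}\qquad\pi\equiv1+\varpi_v\pmod{\mathfrak p_v^2}\ \ \text{for all}\ \ v\in V(N)
$$
on $\pi\in\cO_k$ define an invertible class modulo $\beta\prod_{v\in V(N)}\mathfrak p_v^2$. By Theorem \ref{T:Dir}, this class contains a generator $\pi$ of a $\Q$-split prime $w\notin S$. Then $\pi$ is prime to $\beta$, and $v(\pi-1)=1$ for all $v\in V(N)$. We identify $k_w$ with $\Q_p$, so that $u,\beta\in\Z_p^\times$ and $\pi\Z_p=p\Z_p$. Let $s$ be the integer that Lemma \ref{L:Open} provides for $u$.

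\smallskip

\emph{Choice of $r$, $t$ and $j$.} Take $r$ and $t$ from Theorem \ref{T:Key}, applied with $c=\beta$. Since $t\equiv1\pmod N$ and $\pi^N\equiv1\pmod\beta$, we have
\begin{equation}\label{E:2}
\pi^t\equiv\pi\equiv a\pmod{\beta\cO}.
\end{equation}
Since $r\equiv\beta\pmod{\pi^s}$, the quotient $\beta/r$ lies in $1+p^s\Z_p$, hence in the closure of $\langle u\rangle$. So $w(\beta-ru^j)\geq t$ for some $j\in\Z$, which means that
\begin{equation}\label{E:3}
ru^j\equiv\beta\pmod{\pi^t\cO}.
\end{equation}
Finally, $r$ divides $\pi^t-1$ and $u$ is a unit, so
\begin{equation}\label{E:4}
1\equiv\pi^t\pmod{ru^j\cO}.
\end{equation}

The congruences (\ref{E:1})--(\ref{E:4}) are, in order, the first four steps of
$$
(a,b)\Rightarrow(a,\beta)\Rightarrow(\pi^t,\beta)\Rightarrow(\pi^t,ru^j)\Rightarrow(1,ru^j)\Rightarrow(1,0),
$$
and the fifth step is obvious.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:BG}]
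We recall the argument of \cite{MRS}. Since the class number is finite, $\cO=\cO_k[1/z]$ for some nonzero $z\in\cO_k$. Put $h=\mathrm{diag}(z,z^{-1})$. Conjugation by $h$ multiplies the off-diagonal entries by $z^{\pm2}$, so $E_{12}(\cO)\subset\langle h\rangle E_{12}(\cO_k)\langle h\rangle$. The group $E_{12}(\cO_k)$ is a product of $[k:\Q]$ cyclic groups. The same holds for $E_{21}$, and Theorem \ref{T:Main} finishes the proof.
\end{proof}

\section{Example}

In the totally imaginary case, the preliminary step from $b$ to $\beta$ in (\ref{E:Chain}) cannot be avoided. The obstruction is the residue symbol of the first row, familiar from the work of Kubota \cite{Ku} and Bass--Milnor--Serre \cite{BMS}.

\begin{prop}
If $k$ is totally imaginary, then some matrix in $\SL_2(\cO_k)$ is not a product of five elementary matrices.
\end{prop}

\begin{proof}
For relatively prime $x,y\in\cO_k$ with $y\equiv1\pmod 8$, consider the quadratic Jacobi symbol $\js{x}{y}$. For fixed $y$, it depends only on $x$ modulo $y$. There are no real places, and $y$ is a square in every dyadic completion. So for $x\neq0$, Hilbert's reciprocity law $\prod_v(x,y)_v=1$ (see \cite[Ch.~VI, \S8]{Ne}) reads
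$$
\js{x}{y}=\prod_{v\notin V(2)}\js{y}{\mathfrak p_v}^{v(x)},
$$
the product being taken over the primes $v$ dividing $x$. Hence $\js{-1}{y}=1$, and for fixed $x$ the symbol depends only on $y$ modulo $x$. (The last statement is trivial for $x=0$.)

Choose a prime element $a\equiv1\pmod8$, and an element $b\in8\cO_k$ that is not a square modulo $a$. Since $a$ is prime to $8b$, there is a matrix
$$
A=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL_2(\cO_k)\quad\text{with}\ \ c\in8\cO_k.
$$
From $bc\equiv-1\pmod a$ we get $\js{c}{a}=\js{b}{a}=-1$.

Suppose that $A$ is a product of five elementary matrices. After merging neighbors of the same type and inserting identity matrices, we may assume that the types alternate. The conditions on $b$ and $c$ are symmetric, so after transposing if necessary we may assume that the first factor is lower triangular. The first rows of the partial products are then
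$$
(1,0),\quad(1,x),\quad(y,x),\quad(y,b),\quad(a,b),
$$
where $y\equiv1\pmod x$, $b\equiv x\pmod y$ and $a\equiv y\pmod b$. In particular $y\equiv1\pmod8$, and
$$
-1=\js{b}{a}=\js{b}{y}=\js{x}{y}=\js{x}{1}=1,
$$
a contradiction.
\end{proof}

If $[k:\Q]\geq4$, then $\cO_k^\times$ is infinite, so the bound in Theorem \ref{T:Main} is attained for all these rings.

\begin{thebibliography}{KPV2}

\bibitem[BMS]{BMS} H.~Bass, J.~Milnor, J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem[CW]{CW} G.~Cooke, P.~J.~Weinberger, \emph{On the construction of division chains in algebraic number rings, with applications to $\SL_2$}, Comm. Algebra \textbf{3} (1975), 481--524.

\bibitem[Ha]{Ha} H.~Hasse, \emph{\"Uber die Dichte der Primzahlen $p$, f\"ur die eine vorgegebene ganzrationale Zahl $a\neq0$ von durch eine vorgegebene Primzahl $l\neq2$ teilbarer bzw.\ unteilbarer Ordnung mod.\ $p$ ist}, Math. Ann. \textbf{162} (1965), 74--76.

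\bibitem[JZ]{JZ} B.~W.~Jordan, Y.~Zaytman, \emph{On the bounded generation of arithmetic $\SL_2$}, Proc. Natl. Acad. Sci. USA \textbf{116} (2019); arXiv:1810.12972.

\bibitem[Ku]{Ku} T.~Kubota, \emph{Ein arithmetischer Satz \"uber eine Matrizengruppe}, J. Reine Angew. Math. \textbf{222} (1966), 55--57.

\bibitem[KPV1]{KPV1} B.~Kunyavski\u{\i}, E.~Plotkin, N.~Vavilov, \emph{Bounded generation and commutator width of Chevalley groups: function case}, arXiv:2204.10951.

\bibitem[KPV2]{KPV2} B.~Kunyavski\u{\i}, E.~Plotkin, N.~Vavilov, \emph{Uniform bounded elementary generation of Chevalley groups}, arXiv:2307.15756.

\bibitem[MRS]{MRS} A.~V.~Morgan, A.~S.~Rapinchuk, B.~Sury, \emph{Bounded generation of $\SL_2$ over rings of $S$-integers with infinitely many units}, Algebra Number Theory \textbf{12} (2018), 1949--1974.

\bibitem[Mo]{Mo} D.~W.~Morris, \emph{Bounded generation of $\SL(n,A)$ (after D.~Carter, G.~Keller, and E.~Paige)}, New York J. Math. \textbf{13} (2007), 383--421.

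\bibitem[Ne]{Ne} J.~Neukirch, \emph{Algebraic Number Theory}, Grundlehren Math. Wiss. \textbf{322}, Springer, 1999.

\bibitem[Pe]{Pe} A.~Perucca, \emph{The order of the reductions of an algebraic integer}, arXiv:1107.4595.

\bibitem[Vas]{Vas} L.~N.~Vaserstein, \emph{The group $\SL_2$ over Dedekind rings of arithmetic type}, Mat. Sb. \textbf{89(131)} (1972), 313--322.

\bibitem[Vs]{Vs} M.~Vsemirnov, \emph{Short unitriangular factorizations of $\SL_2(\Z[1/p])$}, Q. J. Math. \textbf{65} (2014), 279--290.

\end{thebibliography}

\end{document}
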